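# An open image theorem for postcritically finite polynomials of prime degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a number field and let $f\in K[x]$ have degree $d\ge2$. Let $P$ be the union of the forward orbits of the finite critical values of $f$. Call $f$ *postcritically finite* (PCF) if $P$ is finite. Call it *special* if it is conjugate over $\bar K$ to $x^d$ or to $\pm\mathrm{Ch}_d$, where $\mathrm{Ch}_d$ is the Chebyshev polynomial.

The iterated preimages of a transcendental $t$ form a $d$-ary tree $T$. Put
$$A=\mathrm{Gal}(K(T)/K(t)),\qquad G=\mathrm{Gal}(\bar K(T)/\bar K(t))\trianglelefteq A .$$
For $a\in K\setminus P$, a specialization $t\mapsto a$ embeds the *arboreal Galois group*
$$H=\mathrm{Gal}\Big(\bigcup_nK(f^{-n}(a))\Big/K\Big)$$
in $A$. Write $A(n),G(n),H(n)$ for the groups induced on level $n$.

The *finite index problem* asks whether $[A:H]<\infty$ apart from explicit obstructions. It is the dynamical analogue of Serre's open image theorem. König's paper [K], *On the set of stable primes for postcritically infinite maps over number fields*, proves cases of one consequence of this expectation. It stresses the difficulty of treating all $a$ at once, and notes that for PCF maps even that consequence seems out of reach of known methods.

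### Previous results

The best results I know are the following. I am citing them from memory.

* For postcritically infinite maps over number fields, general finite index theorems assume the $abc$ or Vojta conjectures (Gratton–Nguyen–Tucker, Bridy–Tucker). Bridy–Doyle–Ghioca–Hsia–Tucker have unconditional results over function fields.
* For particular PCF maps, $H=A$ is known under conditions on $a$ (Benedetto–Faber–Hutz–Juul–Yasufuku, Bouw–Ejder–Karemaker, Ahmad–Benedetto–Cain–Carroll–Fang). Pink and Adams–Hyde describe $G$ for quadratic and unicritical polynomials.
* For PCF $x^{p^s}+c$, Benedetto–Ghioca–Juul–Tucker prove $H=A$ for $a$ outside a thin set.

To my knowledge, finite index for *all* admissible base points was not known for any non-special polynomial over a number field.

### New results

Let $\gamma_r$ denote the terms of the closed lower central series.

**Theorem A.** *Let $f\in K[x]$ be PCF and non-special. Assume that $f$ has prime degree $p$, or that $f=x^d+c$ with $d$ a power of a prime $p$. Let $a\in K\setminus P$ be any non-periodic point.*

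1. *$H$ contains $\gamma_r(N)$ for some $r$ and some open subgroup $N\le G$. Moreover $[A(n):H(n)]\le C^n$ for some constant $C$, and $\log|H(n)|/\log|A(n)|\to1$.*
2. *If $f$ is not conjugate to a polynomial $x^d+c$ with $0$ periodic, then $[A:H]<\infty$.*
3. *Let $f=x^d+c$ with $0$ periodic, and let $\mathcal U$ be the multiplicative group generated by the functions $v-b$, for $v\in T$ and $b\in P$. Then $[A:H]<\infty$ if and only if no nonconstant element of $\mathcal U$ specializes to a root of unity.*

The hypotheses on $a$ are necessary. If $a\in P$, the tree degenerates, and if $a$ is periodic, $H$ fixes an end. The obstruction in (3) does occur, for example for $f=x^2-1$ and $a=1$.

A prime is *stable* for $(f,a)$ if every $f^n-a$ is irreducible of full degree modulo it. Theorem A completes König's results in prime degree to a classification.

**Theorem B.** *Let $f\in K[x]$ have prime degree $p$. If $f$ is conjugate over $\bar K$ to $\pm \mathrm{Ch}_p$ or to a PCF polynomial $x^p+c$, then the stable primes of $(f,a)$ have positive density for all $a$ outside a thin set. Otherwise they have density zero for every $a\in K$.*

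Both theorems are unconditional. I obtain no effective bound for the index, and I do not settle König's conjecture for postcritically infinite polynomials of composite degree.

### Method

Wild ramification makes traces down $j$ steps of a backward orbit almost divisible by $d^j$. If $H$ is too small, certain of these traces are values of fixed algebraic functions at points of small height. By $p$-adic equidistribution, all monodromy conjugates of these functions are then divisible by $d^j$. A monodromy element supported on a small subtree isolates one term of the trace and gives a contradiction.

Playing ramification against equidistribution is inspired by work of Amoroso–Dvornicich and Habegger on heights. The Frattini argument in §2 extends the one used by Serre and by Benedetto–Ghioca–Juul–Tucker.

### Results used

Besides standard facts, and results of [K] quoted in §8, we use the following.

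**(E1)** For an ample line bundle with a semipositive adelic metric on a projective variety $X/K$, the Galois orbits of a generic sequence with heights tending to $h(X)$ equidistribute at each place to the normalized Chambert-Loir measure (Yuan, *Invent. Math.* 173). Here *generic* means eventually leaving every proper subvariety. For a metric given by an ample bundle on a normal model, this measure gives positive mass to the point attached to each component of the special fibre (Chambert-Loir, *J. reine angew. Math.* 595).

**(E2)** For a non-special polynomial $F$, an irreducible $(F\times F)$-invariant plane curve that is neither horizontal nor vertical has the form $y=q(x)$ or $x=q(y)$, with $q$ a polynomial commuting with $F$ (Medvedev–Scanlon, *Ann. of Math.* 179). If $\deg q>1$, then $q$ and $F$ have a common iterate (Ritt, *Trans. AMS* 25). Iterates of non-special polynomials are non-special.

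**(E3)** An abelian variety over $K$ has finite torsion over $K(\mu_\infty)$ (Ribet, appendix to Katz–Lang, *Enseign. Math.* 27).

### Normalization

Until §8, $f$ and $a$ are as in Theorem A. We may enlarge $K$ and conjugate $f$. Fix a $p$-adic absolute value on $\bar K$, inducing a prime $\mathfrak p$ of $K$. We may assume that
$$f\text{ is monic},\qquad f\equiv x^d \pmod{\mathfrak p},\qquad f'/d\text{ has }\mathfrak p\text{-integral coefficients}.\tag{1.1}$$

For $x^d+c$, finiteness of the critical orbit gives $|c|\le1$, and we translate a fixed point to $0$.

In prime degree, make $f$ monic with $f(0)=0$, and write $f'=p\prod(x-c_i)$. Suppose $R=\max|c_i|>1$. Integrating $f'$ shows that $|f(x)|=|x|^p$ for $|x|\ge R$, so a critical point escapes to infinity. Hence $R\le1$, and (1.1) follows.

## 2. The generic group

Subgroups are closed, homomorphisms are continuous, and generation is topological. A *deep* vertex is one of sufficiently large level. Write $T_v$ for the subtree at $v$, and $[v]\subset\partial T$ for its set of ends. Let $\mathrm{St}(n)\le A$ be the stabilizer of level $n$. Let $\mathrm{rist}(v)\le G$ be the subgroup acting trivially outside $T_v$.

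Let $\Omega=\overline{K(t)}$. For each level-one vertex $x$, choose a $\bar K$-automorphism $\iota_x$ of $\Omega$ sending $t$ to $x$. Composing these gives an automorphism $\iota_v$ for every vertex $v$, identifying $T$ with $T_v$. For $g\in A$ and $J\le A$, define the *sections*
$$g_v=\iota_{gv}^{-1}g\iota_v\in A,\qquad J_v=\{g_v:g\in J,\ gv=v\}.$$
Then $A_v=A$ and $G_v=G$, and $g_v$ has the same image as $g$ in $A/G$.

We use three basic facts.

* $G$ is finitely generated, since $P$ is finite. Also $A/G=\mathrm{Gal}(K^c/K)$, where $K^c=\bar K\cap K(T)$. Puiseux expansion at infinity gives $K^c\subset K(\mu_{p^\infty})$. So open subgroups of $A$ and of $G$ are finitely generated, and have finitely many subgroups of each finite index.
* For $N$ open in $G$, let $N^\circ$ be the intersection of its subgroups of index at most $d!$. This is open. Finite simple quotients of $N$ have order at most $d!$, so
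$$M\trianglelefteq N,\quad MN^\circ=N\quad\Longrightarrow\quad M=N.\tag{2.1}$$
* An inertia generator $\omega\in G$ at infinity is transitive on every level. We identify $\partial T$ with $\mathbb Z_p$ so that $\omega$ is translation by $1$. The sets $[v]$ of level $n$ are then the cosets of $d^n\mathbb Z_p$.

The first lemma is a standard device for subdirect products; compare Bridson–Howie–Miller–Short.

**Lemma 2.1.** *Let $X_1,\dots,X_r,Y_1,\dots,Y_s$ be normal subgroups of a profinite group. If $\Lambda\le X_iY_j$ for all $i,j$, then $\gamma_{rs}(\Lambda)\le(\bigcap X_i)(\bigcap Y_j)$.*

*Proof.* Expand the iterated commutator of the $rs$ groups $X_iY_j$. Each resulting commutator involves every $X_i$ or every $Y_j$, and lies in the intersection of its entries. ∎

**Lemma 2.2.** *There is an open characteristic subgroup $G^*\le G$ with the following property. If $U\trianglelefteq G$ is open, then for all deep $v$ the group $U_v$ contains $G^*$, and its fixed field is $\bar K((t-b)^{1/\ell})$ for some $b\in\bar K$ and some $\ell$ prime to $p$.*

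*Proof.* The group $U_v$ is normal in $G$, has index at most $[G:U]$, and depends only on the level of $v$. The resulting sequence of groups is therefore eventually periodic. So it suffices to treat an open normal $W$ with $W_v=W$ for $v$ of some level $m>0$, and to bound $[G:W]$ in terms of $f$.

Let $\pi:Y\to\mathbb P^1$ be the corresponding Galois cover, with function field $L$. We have $\iota_vL\subset L(v)$, and comparing degrees over $\bar K(v)$ gives equality. Hence there is a map $q:Y\to Y$ of degree $d^m$ such that $\pi q=f^m\pi$, and $L$ is generated by $\pi$ and $q^*L$.

The set $\pi^{-1}(\infty)$ is totally invariant under $q$. By Riemann–Hurwitz, $Y=\mathbb P^1$ and this set has at most two points. If it has two, then in suitable coordinates $\pi=y^\ell+y^{-\ell}$ and $q=\lambda y^{\pm d^m}$, which makes $f^m$ special. So it has one, and we may take $\pi=b+y^\ell$ with $q$ a polynomial.

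Assume $\ell>1$. Since $q^\ell$ is a polynomial in $y^\ell$, we have $q=y^rh(y^\ell)$ with $h(0)\ne0$. The generation property gives $\gcd(r,\ell)=1$. Since $r\equiv d^m \pmod\ell$, it follows that $p\nmid\ell$. Now
$$f^m(b+X)-b=X^rh(X)^\ell,$$
and $h$ is nonconstant because $f$ is non-special.

Thus $b$ is periodic, the local degrees along its cycle are prime to $\ell$, and $f^m$ has local degree divisible by $\ell$ at some preimage of $b$. An orbit visits each non-periodic point at most once. So $\ell$ divides the product of the local degrees of $f$ at its finite critical points. This is the required bound. ∎

Call $N\le G$ *almost normal* if its normalizer in $G$ is open. Let $\Sigma(N)$ be the set of ends with infinite $N$-orbit. This set is unchanged on passing to an open subgroup of $N$.

**Lemma 2.3.** *Let $N$ be almost normal. Then $\Sigma(N)$ is a finite union of open orbits. For every deep $v$, one of the following holds:*

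* *$[v]\cap\Sigma(N)=\emptyset$ and $N_v=1$;*
* *$[v]\subset\Sigma(N)$, and $N_v$ is transitive on $\partial T$ and contains $G^*$.*

*If $1\ne N\trianglelefteq G$, then $\Sigma(N)=\partial T$.*

*Proof.* Choose $n$ such that $\omega^{d^n}$ normalizes $N$. On each coset of $d^n\mathbb Z_p$, the $N$-orbits cut out the cosets of a closed subgroup of $d^n\mathbb Z_p$. That subgroup is zero or open. So each orbit either is open or meets each coset of $d^n\mathbb Z_p$ at most once. By compactness, this proves everything except $N_v\supset G^*$. For the last assertion, take $n=0$.

Let $U$ be the normalizer of $N$ in $G$, and put $V=(G^*)^\circ$. For $v$ of level $m$ with $[v]\subset\Sigma(N)$, set
$$S=\{g\in U:gv=v,\ g_v\in V\}.$$
Then $[G:S]=O(d^m)$, while $[NS:S]\ge|Nv|\gg d^m$. So $NS$ has bounded index, and contains an open normal subgroup $U'$ of $G$ independent of $v$.

For deep $v$, Lemma 2.2 gives $N_vV\supset U'_v\supset G^*$. Also $N_v$ is normalized by $U_v\supset G^*$. Now apply (2.1) to $N_v\cap G^*\trianglelefteq G^*$. ∎

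**Lemma 2.4.**

*(a) If almost normal subgroups $M,N$ normalize each other, then $\Sigma([M,N])=\Sigma(M)\cap\Sigma(N)$. In particular, $\Sigma(\gamma_r(U))=\partial T$ for every open $U\le G$.*

*(b) $\Sigma(\mathrm{rist}(v))=[v]$ for every $v$.*

*(c) An almost normal $N$ with $\Sigma(N)=\partial T$ contains $\gamma_r(U)$ for some $r$ and some open characteristic $U\le G$.*

*Proof.* We first find an infinite group acting trivially on a subtree.

We have $|f^{-1}(P)|=d|P|-(d-1)$. If every point of $f^{-1}(P)\setminus P$ were critical, this would force $|P|\le2$. If $|P|=1$, then $f$ is conjugate to $x^d$. If $|P|=2$, there would be $d-1$ simple critical points outside $P$. Normalizing $P=\{\pm2\}$, we would get $d^2(f^2-4)=(x^2-4)f'^2$, so $f=\pm\mathrm{Ch}_d$.

Hence some noncritical $w\notin P$ has $f(w)\in P$. An inertia generator at $f(w)$ is nontrivial, and acts trivially on $T_x$ for some level-one vertex $x$.

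Let $Z\neq1$ be the pointwise stabilizer of $T_x$ in $G$. It is almost normal. If it were finite, its finitely many conjugates would generate a finite normal subgroup by Dietzmann's lemma, contradicting Lemma 2.3. So $Z$ is infinite, and $\emptyset\ne\Sigma(Z)\ne\partial T$.

(a) Suppose $G^*$ were abelian. A deep section of $G^*$ would then be abelian and transitive, and so would act freely on $\partial T$. That section contains $G^*$, which contradicts $Z\cap G^*\ne1$.

So for deep $v$ with $[v]\subset\Sigma(M)\cap\Sigma(N)$, we have $[M,N]_v\supset[G^*,G^*]\neq1$. Lemma 2.3 gives one inclusion, and $[M,N]\le M\cap N$ gives the other.

(b) The sets $\Sigma(N)$, for $N$ almost normal, form a translation-invariant family of clopen sets. The family is closed under finite intersections: intersect two groups with an open subgroup normalizing both, and apply (a).

Let $C$ be the intersection of the members containing $0$. Every member $\Sigma$ satisfies $\Sigma+C\subset\Sigma$. So $C$ is a closed subsemigroup of $\mathbb Z_p$, hence a subgroup. For any $v$, the almost normal group $\{g\in G:gv=v,\ g_v\in Z\}$ gives a member meeting $[v]$ in a nonempty proper subset. Thus $C$ is not open, so $C=0$.

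By compactness, every end in $[v]$ lies in some $\Sigma(N)\subset[v]$. For large $n$, we have $N\cap\mathrm{St}(n)\le\mathrm{rist}(v)$. This proves (b).

(c) Choose $n$ such that $N_v$ is open for all $v$ of level $n$. Choose an open $J\le G\cap\mathrm{St}(n)$ normalizing $N$, and let $Z(v)$ be the kernel of $J\to J_v$. Each $(N\cap J)Z(v)$ is open, and $\bigcap_v Z(v)=1$. Apply Lemma 2.1. ∎

The next result reduces openness to a condition of bounded depth at every vertex.

**Proposition 2.5.** *For every open $U\trianglelefteq A$ there is $k$ with the following property. If $J\le A$ satisfies $J_v\mathrm{St}(k)\supset U$ for all vertices $v$, including the root, then $J\supset U$.*

*Proof.* **Step 1.** We find $k$ and a nontrivial $W\trianglelefteq A$, contained in $G^*\cap U$, such that
$$J\,\mathrm{St}(k)\supset U\ \text{ and }\ J_x\supset U\text{ for all level-one }x\quad\Longrightarrow\quad J\supset W.\tag{2.2}$$
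In this step, "bounded" means independently of $J$ and $k$.

By Lemmas 2.3 and 2.4, choose $j$ so that $(U\cap\mathrm{rist}(x))_w\supset G^*$ whenever $x$ has level one and $w\in T_x$ has level $j$.

Put $I=J\cap\mathrm{St}(j)$. For $u$ of level between $1$ and $j$, the group $I_u$ has bounded index in $A$. Let $Z(u)$ be the kernel of $I\to I_u$. Choose an open characteristic $N\le G$, independent of $J$, that lies in all the groups $I_w$ and $(U\cap\mathrm{St}(j)\cap\mathrm{rist}(x))_w$.

Fix such $x,w$ and a level-one vertex $x'\ne x$. The group $M=Z(x')_w$ lies in $G$ and is normal in $I_w$. We claim that $M\supset N$ if $k$ is large.

Suppose not. By (2.1), $MN^\circ\not\supset N$. There are only finitely many possibilities for the pair $(I_w,MN^\circ)$. So there is an open $O\trianglelefteq I_w$ of bounded index with $M\le O$ and $N\not\le O$.

The map $\chi:I\to I_w/O$ factors through both $I_w$ and $I_{x'}$. The kernels of the two induced maps have bounded index in $A$, so both contain $\mathrm{St}(k_0)$ for a bounded $k_0$.

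Take $g\in U\cap\mathrm{St}(j)\cap\mathrm{rist}(x)$ with $g_w\in N\setminus O$. If $k\ge j+k_0$, some $h\in I$ agrees with $g$ up to level $j+k_0$. Its section at $x'$ shows that $\chi(h)=1$, while its section at $w$ shows that $\chi(h)\ne1$. This proves the claim.

Now fix $x$, and put
$$\Lambda=\{h\in I:h_w\in N\text{ for all level-}j\text{ vertices }w\in T_x\}.$$
The claim gives $\Lambda\le Z(w)Z(x')$ for all such $w$ and all $x'\neq x$. By Lemma 2.1, $J$ contains the copy of $\gamma_r(\Lambda_x)$ supported on $T_x$, with $r$ bounded. The group $\Lambda_x$ has bounded index in $G$, so it contains a fixed open characteristic subgroup $N'$.

The product of the $d$ copies of $\gamma_r(N')$ is an infinite normal subgroup of $A$ contained in $G$. Its intersection $W$ with $G^*\cap U$ satisfies (2.2).

**Step 2.** We show that the Frattini subgroup of $U/W$ is open. By Lemma 2.4(c), $(U\cap G)/W$ has an open nilpotent subgroup $B$ that is normal in $U/W$. The group $B$ is finitely generated and involves finitely many primes, so $\Phi(B)$ is open in $B$. Also $\Phi(B)\le\Phi(U/W)$. The quotient $(U/W)/\Phi(B)$ is finite or virtually $\mathbb Z_p$, so it has open Frattini subgroup. Hence so does $U/W$.

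Enlarge $k$ so that $\mathrm{St}(k)$ lies in $U$ and maps into $\Phi(U/W)$. Then
$$J\,\mathrm{St}(k)\supset U\ \text{ and }\ J\supset W\quad\Longrightarrow\quad J\supset U.\tag{2.3}$$

**Step 3.** Let $J$ be as in the proposition, and put $J'=J\,\mathrm{St}(n)$ for any $n$. Deep sections of $J'$ contain $G^*$, hence contain $U$ by (2.3). Induction towards the root, using (2.2) and (2.3), gives $J'\supset U$. Intersecting over $n$ gives $J\supset U$. ∎

## 3. Traces along backward orbits

The degree statement in the next lemma is a case of the eventual stability theorem of Jones–Levy. The trace estimate is in the spirit of Tate's normalized traces. Related ramification results are due to Cais–Davis and Sing.

**Lemma 3.1.** *There are $\varepsilon_n\to0$ such that, for all large $n$ and all $\alpha\in f^{-n}(a)$, we have $[K(\alpha):K(f(\alpha))]=d$ and*
$$|\mathrm{Tr}_{K(\alpha)/K(f(\alpha))}\,y|\le(1+\varepsilon_n)\,|d|\,|y|\qquad(y\in K(\alpha)).$$

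*Proof.* It suffices to prove both statements over $E=K_{\mathfrak p}$. It also suffices to treat one backward orbit $a=\alpha_0,\alpha_1,\dots$ at a time. Indeed, the degree statement makes the $\mathrm{Gal}(\bar E/E)$-orbit of each end open, so there are only finitely many such orbits.

Let $\nu$ be the valuation with $\nu(E^\times)=\mathbb Z$, and put $E_n=E(\alpha_n)$.

*Coordinates.* If $|a|\le1$, Hensel's lemma gives a periodic point $b_0\in O_E$ congruent to $a$. Let $(b_n)$ be its periodic backward orbit, and put
$$u_n=\alpha_n-b_n,\qquad g_n(X)=f(X+b_n)-b_{n-1}.$$
If $|a|>1$, put $u_n=1/\alpha_n$ and $g_n(X)=1/f(1/X)$. In both cases, (1.1) gives
$$g_n\in XO_E[[X]],\qquad g_n\equiv X^d \pmod{\mathfrak p},\qquad g_n'\in d\,O_E[[X]],\qquad g_n(u_n)=u_{n-1}.$$
Since $a$ is not periodic, $0<\nu(u_n)<\infty$.

*Degrees.* We have $\nu(u_{n-1})\ge\min(d\nu(u_n),\nu(u_n)+1)$. So $\nu(u_n)\to0$, and eventually $\nu(u_{n-1})=d\nu(u_n)$. The positive integers $e(E_n/E)\nu(u_n)$ are then nonincreasing. They therefore equal a constant $m$ for $n\ge n_0$, and $E_n/E_{n-1}$ is totally ramified of degree $d$ for $n>n_0$.

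Let $\varpi_n$ be a uniformizer of $E_n$. Write $u_n=q_n(\varpi_n)$, where $q_n\in O_{E_{n_0}}[X]$ has degree less than $[E_n:E_{n_0}]$. For large $n$, the first unit coefficient of $q_n$ is that of $X^m$. The nonzero terms of $q_n'(\varpi_n)$ have distinct valuations. Hence
$$0\le\eta_n:=\nu(q_n'(\varpi_n))\le\nu(m)+\nu(u_n),$$
so $\eta_n$ is bounded.

*The different is unbounded.* Let $\mathfrak d_n$ be the valuation of the different of $E_n/E_{n_0}$. Fix $j$ with $d^j>m$.

Since $g_i\equiv X^d$ and $d$ is a power of $p$, every conjugate $u'$ of $u_n$ over $E_{n-j}$ satisfies $\nu(u'-u_n)\ge d^{-j}$. By Weierstrass preparation, $q_n(X)-u_n$ is a unit times $\prod_{i=1}^m(X-\rho_i)$ on the open unit disc. So each of the $d^j$ conjugates $\varpi'$ of $\varpi_n$ over $E_{n-j}$ satisfies $\nu(\varpi'-\rho_i)\ge d^{-j}/m$ for some $i$.

Two conjugates must share the same $i$. Therefore $\mathfrak d_n-\mathfrak d_{n-j}\ge d^{-j}/m$ for large $n$, and $\mathfrak d_n\to\infty$.

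*The rate of growth.* The module of differentials of $O_{E_n}/O_{E_{n_0}}$ is generated by $\mathrm d\varpi_n$, and its annihilator has valuation $\mathfrak d_n$. In this module, $\mathrm d\varpi_{n-1}=\lambda\,\mathrm d\varpi_n$ with $\nu(\lambda)=\mathfrak d_n-\mathfrak d_{n-1}$.

Once $\mathfrak d_{n-1}>\eta_{n-1}$, the element $\mathrm du_{n-1}=g_n'(u_n)\,\mathrm du_n$ is nonzero. Comparing the two sides gives
$$\eta_{n-1}+\mathfrak d_n-\mathfrak d_{n-1}=\nu(g_n'(u_n))+\eta_n .$$
Up to a unit power series, $g_n(X)-u_{n-1}$ is the minimal polynomial of $u_n$ over $E_{n-1}$. So $\mathfrak d_n-\mathfrak d_{n-1}\le\nu(g_n'(u_n))$. Thus $\eta_n$ is eventually nonincreasing, and converges. It follows that
$$\liminf(\mathfrak d_n-\mathfrak d_{n-1})\ge\nu(d).$$
Finally, the definition of the different gives
$$\nu(\mathrm{Tr}_{E_n/E_{n-1}}y)\ge\nu(y)+\mathfrak d_n-\mathfrak d_{n-1}-\nu(\varpi_{n-1}),$$
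and $\nu(\varpi_{n-1})\to0$. ∎

## 4. The key estimate

Let $L_0$ be $K(t)$ or $K(t,t')$. Let $L/L_0$ be a finite Galois extension containing $f^{-j}(t)$, with $K$ algebraically closed in $L$. Let $X$ be the normalization in $L$ of $\mathbb P^1$ or $(\mathbb P^1)^2$, respectively. Let $\|\cdot\|$ be an extension to $L$ of the $\mathfrak p$-adic Gauss norm of $L_0$.

By (1.1), every iterated preimage $x\in L$ of $t$ or $t'$ is integral for $\|\cdot\|$ and has transcendental residue. So $\|\cdot\|$ restricts to the Gauss norm on $K(x)$.

**Proposition 4.1.** *For $x\in f^{-j}(t)$, let $\phi_x\in L$ be integral over $O_{K,\mathfrak p}[t]$, respectively $O_{K,\mathfrak p}[t,t']$. Let $Q_n\in X(\bar K)$ be a generic sequence, and put $\beta_n=t(Q_n)$. Assume:*

1. *$\beta_n$, and $t'(Q_n)$ if present, are iterated preimages of $a$ whose levels tend to infinity;*
2. *the map $x(Q_n)\mapsto\phi_x(Q_n)$ on $f^{-j}(\beta_n)$ commutes with $\mathrm{Gal}(\bar K/K(\beta_n))$.*

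*Let $u\in T$ have level $i\le j$. Suppose $g\in\mathrm{Gal}(L/L_0)$ fixes $x$ and $\phi_x$ whenever $x\notin T_u$. Then*
$$\|g\phi_x-\phi_{gx}\|\le|d|^i\qquad\text{for all }x\in f^{-j}(t).$$

*Proof.* For $0\le l<d^j$, put $\psi_l=\sum_xx^l\phi_x$. Fix one $x$, and put $\alpha=x(Q_n)$ and $y=\phi_x(Q_n)$. By (2) and Lemma 3.1, for large $n$ we have $y\in K(\alpha)$ and
$$\psi_l(Q_n)=\mathrm{Tr}_{K(\alpha)/K(\beta_n)}(\alpha^ly).$$
A point of $f^{-m}(a)$ has absolute value at most $\max(1,|a|)^{1/d^m}$. By integrality, all $K$-conjugates of $\alpha$ and $y$ thus have absolute value at most $1+o(1)$. Applying Lemma 3.1 $j$ times, all $K$-conjugates of $\psi_l(Q_n)$ have absolute value at most $|d|^j+o(1)$.

Pull back to $X$ the bundle $O(1)$, or $O(1,1)$, with its $f$-canonical adelic metric. The pullback is ample and semipositive. The height of $X$ is zero by the projection formula, and the heights of the $Q_n$ tend to zero by (1).

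Since $f$ has good reduction at $\mathfrak p$, the metric there comes from the normalization in $L$ of the standard model. By (E1), the Galois orbits of the $Q_n$ converge to a measure that charges *every* extension of the Gauss norm to $L$.

For $B>|d|^j$, these orbits eventually avoid the open set where $\psi_l$ is regular and $|\psi_l|>B$. That set therefore has measure zero. Hence $\psi_l$ has absolute value at most $|d|^j$ for every extension of the Gauss norm. In particular,
$$\|g\psi_l-\psi_l\|\le|d|^j.$$

Put $\Delta_x=g\phi_{g^{-1}x}-\phi_x$, which vanishes for $x\notin T_u$. Then $g\psi_l-\psi_l=\sum_x x^l\Delta_x$. So
$$\Big\|\sum_{x\in T_u}h(x)\Delta_x\Big\|\le|d|^j$$
for every $h\in L[Y]$ of degree less than $d^j$ whose coefficients have norm at most $1$.

Given $x\in T_u$ of level $j$, take
$$h(Y)=\frac{f^{j-i}(Y)-u}{Y-x}.$$
Only the term at $x$ survives. By (1.1), $\|h(x)\|=\|(f^{j-i})'(x)\|=|d|^{j-i}$. Thus $\|\Delta_x\|\le|d|^i$. ∎

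## 5. Open image at deep vertices

Fix a place of $\Omega$ that is the identity on $\bar K$ and sends $t$ to $a$. Write it as $v\mapsto\bar v$. It identifies $T$ with the tree of preimages of $a$, and $H$ with a decomposition group in $A$. We have $HG=A$. The section $H_v$ is the arboreal Galois group of $\bar v$ over $K(\bar v)$.

**Proposition 5.1.** *For each $k$, we have $H_v\mathrm{St}(k)\supset G^*$ for all deep $v$.*

*Proof.* Enlarging $K$ only shrinks the groups $H_v$, so we may assume $A(k)=G(k)$. Suppose the statement fails. Then, for infinitely many $v$, the image of $H_v$ in $G(k)$ is one fixed subgroup $D$ that does not contain the image of $G^*$.

Choose $\phi\in K(f^{-k}(t))$, integral over $O_K[t]$, whose stabilizer is $D$. Let $F(t,Y)$ be its minimal polynomial. For the vertices in question, $F(\bar v,Y)$ has a root $y\in K(\bar v)$.

Make the following choices in order.

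* Let $\delta>0$ be the least distance between distinct roots of $F(t,Y)$, for an extension of the Gauss norm. It does not depend on the extension.
* Choose $i$ with $|d|^i<\delta$, and a vertex $u$ of level $i$.
* By Lemmas 2.3 and 2.4, choose $x_0\in T_u$, of some level $j$, with $\mathrm{rist}(u)_{x_0}\supset G^*$.
* Enlarge $K$ so that it is algebraically closed in $L=K(f^{-j-k}(t))$.

For each of our deep vertices $v$, choose a point $Q$ of $X$ above $\beta=f^j(\bar v)$. By Lemma 3.1, the conjugates of $(\bar v,y)$ over $K(\beta)$ form the graph of a Galois-equivariant function on $f^{-j}(\beta)$. This function has the form $x(Q)\mapsto\phi_x(Q)$, where $\phi_x\in K(T_x)\cap L$ is a root of $F(x,Y)$.

There are finitely many possible families $(\phi_x)$, so one occurs infinitely often. Since $a$ is not periodic, preimages of different levels are distinct. We thus obtain a generic sequence of points $Q$ satisfying the hypotheses of Proposition 4.1.

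Let $g\in\mathrm{rist}(u)$ fix $x_0$. Proposition 4.1 gives $\|g\phi_{x_0}-\phi_{x_0}\|<\delta$. Both elements are roots of $F(x_0,Y)$, so they are equal. Taking sections at $x_0$, we find that $G^*$ fixes a conjugate of $\phi$. Since $G^*$ is normal, its image lies in $D$, a contradiction. ∎

**Theorem 5.2.** *There is an open subgroup of $A$ that is contained in $H_v$ for all deep $v$.*

*Proof.* We first bound $[A:H_vG]=[C_v:K]$, where $C_v=K(\bar v)\cap K^c$.

Choose $j\geq 2$ such that $(G^*\cap\mathrm{rist}(u))_x$ is transitive on $\partial T$ whenever $u$ has level one and $x\in T_u$ has level $j-1$. Let $v$ be deep, and let $v'$ be a sibling of $v$. Apply Proposition 5.1, with $k=j$, at the ancestor $j$ levels above $v$. We obtain $\sigma\in\mathrm{Gal}(\bar K/K)$ that sends $\bar v$ to $\bar v'$ and fixes some $\bar w\in f^{-j}(f^j(\bar v))$.

By Lemma 3.1, $\bar w$ is conjugate to $\bar v$. Since $C_v/K$ is Galois, $C_v\subset K(\bar w)$. So $\sigma$ fixes $C_v$ pointwise. As $v'$ was arbitrary, $C_v\subset K(f(\bar v))$.

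Thus $C_v$ stops growing beyond a fixed level, and $[A:H_vG]$ is bounded. Consequently all the groups $H_vG^*$ contain one open $U\trianglelefteq A$.

Take $k$ from Proposition 2.5 for this $U$. Proposition 5.1 gives $H_v\mathrm{St}(k)\supset U$ for all deep $v$. Proposition 2.5, applied to $H_v$, then gives $H_v\supset U$. ∎

## 6. Independence of different subtrees

It remains to exclude that the Galois action on one subtree determines the action on another. This step plays the role of an isogeny theorem.

**Lemma 6.1.** *If $(\alpha_n)$ and $(\alpha_n')$ are distinct backward orbits of $a$, then for every integer $e$ the points $(\alpha_{n+e},\alpha'_n)$ are Zariski dense in $\mathbb A^2$.*

*Proof.* Applying $f^{|e|}$ to one coordinate reduces us to $e=0$. Suppose the points are not dense.

The Zariski closures of the tails of the sequence stabilize to a proper closed set $Z$ with $(f\times f)(Z)=Z$. Choose $m$ such that $f^m\times f^m$ preserves every component of $Z$. Some component contains $(\alpha_{mn},\alpha'_{mn})$ for infinitely many $n$, and hence for all $n\ge0$.

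Since $a$ is not periodic, this component is a curve that is neither horizontal nor vertical. By (E2), up to exchanging coordinates, it is the graph of a polynomial $q$ commuting with $f^m$. We have $q(a)=a$ and $q\ne\mathrm{id}$.

If $\deg q>1$, a common iterate of $q$ and $f$ fixes $a$. If $\deg q=1$, then $a$ is the only finite fixed point of $q$, so $f^m(a)=a$. In both cases $a$ is periodic, a contradiction. ∎

Choose a level $n_0\ge1$ at which all the sections $H_z$ are open. Enlarge $K$ so that $H$ fixes this level. The sections remain open. For $z$ of level $n_0$, let $Z(z)$ be the kernel of $H\to H_z$. It lies in $G$.

**Proposition 6.2.** *For distinct $z,z'$ of level $n_0$, we have $\Sigma(Z(z')_z)=\partial T$.*

*Proof.* The group $Z(z')_z$ is almost normal. If the claim fails, Lemma 2.3 gives a deep $w\in T_z$ with $Z(z')_w=1$.

Since $H_z$ contains a power of $\omega$, we may assume that $H_w$ contains an element transitive on every level. Use this element to identify $\partial T_w$ with $\mathbb Z_p$.

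Replace $K$ by $K(\bar w)$, which leaves $H_w$ unchanged. Then $h_{z'}\mapsto h_w$ defines a surjection $\theta:H_{z'}\to H_w$ between open subgroups of $A$. It is compatible with the maps to $A/G$.

**Step 1: $\theta$ gives a map of trees.** This is a rigidity argument in the style of Rubin and Lavreniuk–Nekrashevych. For $y$ of depth $n$ in $T_{z'}\cong T$, put
$$R(y)=H_{z'}\cap\mathrm{rist}(y),\qquad S_y=\Sigma(\theta R(y))\subset\partial T_w .$$
The groups $\theta R(y)$ are almost normal and commute with one another. By Lemma 2.4(a), the sets $S_y$ are disjoint.

By Lemma 2.4(b) and (c), $\prod_yR(y)$ contains $\gamma_r(N)$ for some open $N\le G\cap H_{z'}$. The group $\theta N$ is open in $G$, so all orbits of $\gamma_r(\theta N)$ are infinite. On the other hand, an open subgroup of $\prod_y\theta R(y)$ acts trivially outside $\bigcup_y S_y$. Hence the $S_y$ cover $\partial T_w$.

We have $\theta(h)S_y=S_{hy}$. So the nonempty $S_y$ form a translation-invariant clopen partition of $\mathbb Z_p$. They are therefore the cosets of a subgroup, of index $m_n$, say.

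The partition at depth $n+1$ refines the one at depth $n$. For large $n$, the stabilizer of $y$ in the open group $H_{z'}$ is transitive on the children of $y$, so $m_{n+1}=dm_n$. Choose $e$ with
$$d^{n+e-1}<m_n\le d^{n+e}\qquad\text{for all large }n.$$
For $v$ of depth $n+e$ in $T_w$, let $\vartheta(v)$ be the unique $y$ of depth $n$ with $[v]\subset S_y$. The map $\vartheta$ is $H$-equivariant and commutes with $f$. Two vertices with the same image under $\vartheta$ have the same parent.

**Step 2: no such map exists.** Regard $\vartheta$ as a Galois-equivariant map on preimages of $a$.

Let $\delta$ be the least distance between distinct roots of $f(Y)-t$, for an extension of the Gauss norm. Since $f$ is $1$-Lipschitz on the unit disc, distinct roots of any $f^j(Y)-t$ are also at distance at least $\delta$.

Choose $i$ with $|d|^i<\delta$, a vertex $u$ of level $i$, and $1\ne g\in\mathrm{rist}(u)$. Choose $j$ such that $g$ moves a vertex of level $j-1$. Enlarge $K$ so that $A(j)=G(j)$, and put
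$$L=K(f^{-j}(t),f^{-j}(t')).$$
Then $K$ is algebraically closed in $L$. Let $g$ act on $L$ through the first tree, fixing the second.

Take a backward orbit $(\beta_n)$ through $\bar w$. By Lemma 6.1, the points $(\beta_n,\vartheta\beta_n)$ have a generic subsequence. Lift it to points $Q_n$ of $X$. After passing to a further subsequence, there are fixed $\phi_x\in f^{-j}(t')$ with
$$\vartheta(x(Q_n))=\phi_x(Q_n)\qquad(x\in f^{-j}(t)).$$

Proposition 4.1 gives $\|\phi_x-\phi_{gx}\|<\delta$, so $\phi_x=\phi_{gx}$. By Step 1, $x$ and $gx$ have the same parent for every $x$. Thus $g$ fixes level $j-1$, a contradiction. ∎

**Proof of Theorem A(1).** Fix $z$ of level $n_0$. The iterated commutator of the groups $Z(z')$, over all $z'\ne z$, is a subgroup of $H$ supported on $T_z$. By Proposition 6.2 and Lemma 2.4(a) and (c), its section at $z$ contains some $\gamma_s(N')$ with $N'$ open and characteristic in $G$. We can use the same $s$ and $N'$ for every $z$.

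So $H$ contains the product of these $d^{n_0}$ copies of $\gamma_s(N')$, which is a nontrivial normal subgroup of $G$. By Lemmas 2.3 and 2.4(c), $H\supset\gamma_r(N)$ for some open characteristic $N\le G$.

The group $N/\gamma_r(N)(N\cap\mathrm{St}(n))$ has bounded nilpotency class, boundedly many generators, and exponent dividing $(d!)^n$. Its order is therefore at most exponential in $n$. Since $HG=A$, we get $[A(n):H(n)]\le C^n$.

For each $i$, Lemma 2.4(b) gives a constant $c_i>0$ with $|G(n)|\ge(c_id^n)^{d^i}$ for large $n$. Hence $\log|G(n)|/n\to\infty$, and the limit in (1) follows. ∎

## 7. Finite index

We now determine the abelian quotients of open subgroups of $G$. For a finitely generated abelian profinite group $B$, write $B_{\mathbb Q_p}$ for its pro-$p$ part tensored with $\mathbb Q_p$.

**Proposition 7.1.** *Let $N\le G$ be open and characteristic, let $\ell$ be a prime, and let $\chi:N\to\mathbb Q_\ell$ be a nonzero homomorphism. Then $\ell=p$. Moreover, for every $n$ there are homomorphisms $\chi_v:N_v\to\mathbb Q_p$, indexed by the vertices of level $n$, such that*
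$$\chi(g)=\sum_v\chi_v(g_v)$$
*on an open subgroup of $N$.*

*Proof.* Let $Y$ be the smooth projective curve corresponding to $N$. Let $Y'$ be the complement of the points above $P\cup\{\infty\}$. An open $A'\le A$ with $A'\cap G=N$ gives a model of $Y$ over a number field $K'$. Enlarge $K'$ so that the removed points are rational.

The Galois action on $\mathrm{Hom}(N,\mathbb Q_\ell)\subset H^1(Y',\mathbb Q_\ell)$ factors through $A'/N\le A/G$. So it is trivial over $K'(\mu_{p^\infty})$. By (E3), this subspace meets $H^1(Y,\mathbb Q_\ell)$ trivially. Taking residues therefore embeds it in a power of $\mathbb Q_\ell(-1)$.

This forces $\ell=p$. It also proves the following statement, for every open characteristic $N$.

> **(7.1)** If $\sigma\in\mathrm{Gal}(\Omega/K(t))$ has $p$-adic cyclotomic character $\kappa$, then for all sufficiently divisible $m$, conjugation by $\sigma^m$ acts on $N^{\rm ab}_{\mathbb Q_p}$ as $\kappa^m$.

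For $v$ of level $n$, the section at $v$ of the commutator subgroup of $N\cap\mathrm{rist}(v)$ is a nontrivial normal subgroup of $G$. By Lemma 2.4(c), choose $r$ and an open characteristic $M\le\bigcap_vN_v$ such that all these sections contain $\gamma_r(M)$. Put
$$S_i=\{g\in N\cap\mathrm{St}(n):g_v\in\gamma_i(M)\text{ for all }v\text{ of level }n\}.$$
Then $S_1$ is open in $N$, and $S_r\le[N,N]\le\ker\chi$.

Choose $\sigma$ with $\kappa$ of infinite order. Take $m$ so divisible that $\sigma^m$ fixes level $n$, acts as $\kappa^m$ on $N^{\rm ab}_{\mathbb Q_p}$, and has all its level-$n$ sections acting as $\kappa^m$ on $M^{\rm ab}_{\mathbb Q_p}$. This is possible by (7.1).

Since $S_i/S_{i+1}$ embeds in $(\gamma_i(M)/\gamma_{i+1}(M))^{d^n}$, the element $\sigma^m$ acts on $(S_i/S_{i+1})_{\mathbb Q_p}$ as $\kappa^{mi}$. But $\chi(\sigma^mg\sigma^{-m})=\kappa^m\chi(g)$. Descending induction on $i$ gives $\chi(S_2)=0$.

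Hence $\chi|_{S_1}$ extends to a linear functional on $\bigoplus_vM^{\rm ab}_{\mathbb Q_p}$. The group $N$ acts on this space through a finite quotient, and $\chi$ is $N$-invariant. By averaging, we may take the functional to be $N$-invariant.

Its component at $v$ is then an $N_v$-invariant homomorphism $M\to\mathbb Q_p$. This extends to $N_v$ by the transfer, divided by $[N_v:M]$. ∎

Fix an open characteristic $N\le G$ with $H\supset\gamma_r(N)$. The group $N/\gamma_r(N)$ is finitely generated, is nilpotent, and involves finitely many primes. So any subgroup of it with open image in $N^{\rm ab}$ is open. Since $HG=A$, we conclude:

> **(7.2)** If $[A:H]=\infty$, then some nonzero homomorphism $\chi:N\to\mathbb Q_p$ vanishes on $H\cap N$.

**Proof of Theorem A(2).** In this case no finite periodic critical point has local degree divisible by $p$. So the $p$-parts of the local degrees of all iterates at finite points are bounded. The inertia groups in $G$ at finite points therefore have finite $p$-part.

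For deep $v$, Lemma 2.2 says that $N_v$ corresponds to a cover $\mathbb A^1\to\mathbb A^1$. Since $\mathbb A^1_{\bar K}$ is simply connected, $N_v$ is generated by its inertia groups at finite points. Hence $\mathrm{Hom}(N_v,\mathbb Q_p)=0$.

Proposition 7.1 now gives $\mathrm{Hom}(N,\mathbb Q_p)=0$, and (7.2) shows that the index is finite. ∎

**Proof of Theorem A(3).** Use the coordinate in which $f=x^d+c$. For $b=f^i(0)$ with $i\ge1$, we have
$$v-b=\pm\prod_{x\in f^{-i}(v)}x.$$
These $x$ come in $\mu_d$-orbits, and they lie in $\mathcal U$ because $0\in P$. So every element of $\mathcal U$ is, up to sign, a $d$-th power in $\mathcal U$.

It follows that the Galois extension $K(T)$ of $K(t)$ contains $\mu_{p^\infty}$ and all $p$-power roots of elements of $\mathcal U$. Each $u\in\mathcal U$ therefore has a Kummer character $k_u$, defined on an open subgroup of $G$, with values in $\mathbb Z_p(1)\cong\mathbb Z_p$. On an open subgroup of $H\cap G$, it is the Kummer character of $\bar u$.

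Suppose $u$ is nonconstant and $\bar u$ is a root of unity. Then $k_u$ is nonzero on every open subgroup of its domain, but vanishes on an open subgroup of $H\cap G$. So the index is infinite.

Conversely, suppose the index is infinite, and take $\chi$ as in (7.2). Here $G$ is pro-$p$, so Lemma 2.2 gives $N_v=G$ for deep $v$. The space $\mathrm{Hom}(G,\mathbb Q_p)\subset H^1(\mathbb A^1_{\bar K}\setminus P,\mathbb Q_p)$ is spanned by the $k_{t-b}$, for $b\in P$.

By Proposition 7.1, on an open subgroup $\chi$ is a nontrivial linear combination of $k_{u_1},\dots,k_{u_s}$ with $u_i\in\mathcal U$. We may take the $u_i$ multiplicatively independent modulo constants.

By Kummer theory, multiplicatively independent elements of a number field $K'$ have linearly independent Kummer characters over $K'(\mu_{p^\infty})$. So the $\bar u_i$ are multiplicatively dependent. Some nonconstant monomial in the $u_i$ thus specializes to $1$. ∎

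## 8. Stable primes: proof of Theorem B

Put $K_n=K(f^{-n}(a))$. We use three results of [K].

* **Corollary 1.3.** For postcritically infinite $f$ of prime degree, the stable primes have density zero, for every $a$.
* **Theorem 1.2(2).** For unicritical PCF $f$, they have positive density for all $a$ outside a thin set.
* **Corollary 2.2(a).** They have density zero if, for infinitely many $n$, the group $\mathrm{Gal}(K_n/K_{n-1})$ contains a nontrivial element of order prime to $\deg f$.

It remains to treat PCF polynomials that are not unicritical. For these, $p$ is odd.

**The Chebyshev case.** Here $G(n)$ is dihedral of order $2p^n$. So $A(n)$ normalizes $\langle\omega\rangle$, and acts by affine maps on $\mathbb Z/p^n$. For odd $p$, such a map is a $p^n$-cycle exactly when its reduction modulo $p$ is a $p$-cycle.

Let $a\notin P$. Since $P$ is finite, outside one finite set of primes all the $f^n-a$ have separable reduction of full degree. Outside that set, the stable primes are thus exactly those modulo which $f-a$ is irreducible. By Chebotarev's theorem, these have positive density whenever $f-a$ is irreducible over $K$. By Hilbert's irreducibility theorem, this holds for $a$ outside a thin set.

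**The non-special case.** If $a$ is periodic or lies in $P$, some $f^n-a$ is reducible, so there are no stable primes. Otherwise $H$ is open in $A$, by Theorem A(2).

Suppose $\mathrm{Gal}(K_n/K_{n-1})$ were a $p$-group for all large $n$. Then $H$, and hence $G$, would have an open normal pro-$p$ subgroup. By Lemma 2.2, a deep section $W$ of this subgroup of $G$ corresponds to a cover with at most one finite branch point.

Since $|P|\ge2$, the pro-$p$ group $W$ contains the nontrivial inertia group at some point of $P$. But $f$ is not unicritical, so all its local degrees at finite points are less than $p$. That inertia group therefore has order prime to $p$, a contradiction.

So Corollary 2.2(a) of [K] applies, and the stable primes of $(f,a)$ have density zero. ∎
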